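# Finiteness for Calabi–Yau manifolds with polyhedral effective cone

Claude

*Autonomous unpublished manuscript*

*Abstract.* Yau's finiteness conjecture predicts that the Calabi–Yau manifolds of a given dimension form finitely many deformation families. We prove it, in every dimension $n$, for those which are Mori dream spaces of Picard number greater than $n$. No polarization, fibration or topological invariant is prescribed. This extends Nikulin's finiteness theorem for K3 surfaces to all dimensions. The main step shows that a polyhedral effective cone of dimension greater than $n$ contains a big divisor with bounded Seshadri constant.

*Keywords:* Calabi–Yau manifolds, boundedness, Mori dream spaces, volume, Seshadri constants

Mathematics Subject Classification 2020: Primary 14J32, Secondary 14C20, 14E30, 14J10

## INTRODUCTION.

Given a complex projective manifold $X$ of dimension $n$, the classes of effective divisors span a convex cone $\mathrm{Eff}(X)$, whose dimension is the Picard number $\rho(X)$. We call this cone *finitely generated* if it is spanned by finitely many effective divisors. This holds when $X$ is a *Mori dream space*, that is, when $h^1(\mathcal O_X)=0$ and the Cox ring of $X$ is finitely generated [Hu & Keel 00].

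Suppose that $K_X\sim0$. We call $X$ *irreducible* if it is simply connected and not a product, and *Calabi–Yau* if in addition $h^2(\mathcal O_X)=0$. Our main result (Theorems 4.1 and 4.3) is as follows.

> *Fix $n$. The irreducible $n$-folds with $\rho>n$ and finitely generated effective cone are bounded in codimension one. The Calabi–Yau $n$-folds with $\rho>n$ which are Mori dream spaces form finitely many deformation families.*

Here *bounded in codimension one* means that each is isomorphic in codimension one to a fibre of one fixed projective morphism of schemes of finite type.

In Section 1, we show that a divisor contracted by a big class has bounded size relative to that class (Theorem 1.2). It follows that, when the Seshadri constant of the class is large, each suitably placed prime summand accounts for nearly $1/n$ of its volume.

In Section 2, an elementary argument on polyhedral cones produces a class with $n+1$ such summands. Its Seshadri constant is therefore bounded (Theorem 2.2).

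In Section 3, we show that a bounded Seshadri constant forces either a bounded volume or a fibration with bounded polarized fibres (Theorem 3.1). In Section 4, we combine this with known results on such fibrations and deduce the main result.

## 0. THE GEOMETRIC BACKGROUND.

The cubic form of a Calabi–Yau threefold gives the volume function on its Kähler cone. The geometry of this function was studied in [Wilson 04, Wilson 06], with the aim of constraining which Calabi–Yau threefolds can exist. Wilson later asked whether the cubic form and $c_2$ determine a threefold up to finitely many families [Wilson 21], and an affirmative answer has recently appeared in [BCY 26]. Behind these questions lies the conjecture of Yau that there are only finitely many families altogether. In this paper we leave the intersection form free, and play the volume function against the shape of the effective cone.

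The known cases of Yau's conjecture assume a bounded polarization [Birkar 23] or a fibration. Fibred threefolds are bounded by [Gross 94, FHS 25, EFGMS 25]. In higher dimensions one has boundedness in codimension one when the fibres carry a polarization of bounded degree [BDS 24, Jiao 25, JJZ 26]. The difficulty in general is to find any divisor of bounded degree.

For K3 surfaces there may be no such divisor, but polyhedrality supplies one. A theorem of Nikulin says that the K3 surfaces with polyhedral effective cone and $\rho\ge3$ form finitely many families, whereas for $\rho=2$ there are infinitely many (see [Nikulin 00] and its references). The proof finds a "narrow part" of a hyperbolic polyhedron, and Section 2 may be seen as a substitute for this method.

Earlier extensions of these ideas to higher dimension bound the Picard number. Nikulin and Shokurov obtained $\rho\le40$ for Calabi–Yau threefolds with polyhedral nef cone, no small contraction and no fibration [Nikulin 96]. The preprint [Xu 26] bounds $\rho$ for threefolds with finitely many marked minimal models. Another version of it announces a bound on $\rho$ in all dimensions, obtained from Seshadri constants away from a set of codimension two. We do not use these results. As K3 surfaces show, a bound on the Betti numbers does not in itself bound the number of polarized families.

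Our hypothesis is a natural one. The cone conjecture of Morrison and Kawamata, together with abundance, predicts that a Calabi–Yau manifold is a Mori dream space exactly when its group of birational automorphisms is finite. Examples with $n=3$ and $4\le\rho\le9$ are the general Weierstrass models over del Pezzo surfaces of degrees $7,\dots,2$.

## 1. EXCEPTIONAL DIVISORS AND SESHADRI CONSTANTS.

In Sections 1–3, $X$ is any smooth complex projective variety of dimension $n\ge2$ with $K_X\sim0$. For a big $\mathbf Q$-divisor $D$, let $s(mD)$ be the largest $s$ such that $|mD|$ generates $s$-jets at a general point, and set
$$\epsilon(D)=\lim s(mD)/m,$$
the limit being over sufficiently divisible $m$. This *Seshadri constant* is homogeneous in $D$, and does not decrease when an effective $\mathbf Q$-divisor is added to $D$.

For a prime divisor $G$, we set
$$T(D,G)=\sup\{t: D-tG\ \text{is big}\}.$$
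We write $\mathbf B_+(D)$ for the augmented base locus. Thus $G\not\subset\mathbf B_+(D)$ means that $D$ is the sum of an ample class and an effective class not containing $G$.

Since $K_X\sim0$, the divisor $D$ has an ample model $X\dashrightarrow Y$ [BCHM 10]. This is a birational contraction, $Y$ has canonical singularities and $K_Y\sim0$, and the image $A$ of $D$ is ample. Let $p:W\to X$ and $q:W\to Y$ be a common resolution, and put $P=q^*A$. Then
$$p^*D=P+N,\qquad K_W\sim R,$$
where $N$ and $R$ are effective and $q$-exceptional, and the components of $R$ are precisely the $p$-exceptional divisors. The prime divisors in $\mathbf B_+(D)$ are contracted on $Y$. Moreover $\epsilon(D)$ is the usual Seshadri constant of $P$ at a very general point ([Lazarsfeld 04], §5.1).

**Lemma 1.1.** *Let $x\in W\setminus R$ be a point at which $dq$ is not injective, and suppose that $mA$ is Cartier. Let $e_j$ be the codimension, in the space of forms of degree $j\ge1$ on $T_xW$, of the space of degree $j$ terms of sections of $mP$ vanishing to order at least $j$ at $x$. Then*
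$$e_j\ \ge\ \frac{j^{\,n-1}}{(n+1)^{n-1}(n-1)!}.$$

*Proof.* We claim that these forms all have multiplicity at least $j/(n+1)$ at some common point of $\mathbf P(T_xW)$.

Suppose not, and let $\mathfrak b\subset\mathfrak m_x^j$ be the base ideal of the sections in question. On the blow-up of $x$, remove $j$ times the exceptional divisor from $\mathfrak b$. The resulting ideal has order less than $j/(n+1)$ at each point of that divisor, and hence also nearby. So $\mathfrak b$ has order less than $j/(n+1)$ on a punctured neighbourhood of $x$.

The multiplier ideal $\mathcal J(\mathfrak b^{(n+1)/j})$ is therefore trivial on this punctured neighbourhood, and is contained in $\mathfrak m_x^2$ ([Lazarsfeld 04], §§9.3, 9.5). By Nadel vanishing, the sections of $K_W+m'P\sim R+m'P$ generate $1$-jets at $x$, for $m'$ large and divisible. But $R$ is $q$-exceptional and misses $x$, so near $x$ these sections are pulled back from $Y$. Hence $dq$ is injective at $x$, a contradiction.

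Multiplicity $\mu=\lceil j/(n+1)\rceil$ at a point imposes $\binom{\mu+n-2}{n-1}\ge\mu^{n-1}/(n-1)!$ independent conditions on forms of degree $j$, and the lemma follows. ∎

**Theorem 1.2.** *If a prime divisor $G$ is contained in $\mathbf B_+(D)$, then*
$$T(D,G)\ge(n+1)^{-n}\epsilon(D).$$

*Proof.* Take $m$ large and divisible, and put $s=s(mD)$ and $r_k=\binom{n+k}{n}$. Choose $r=r_s$ sections $f_i$ of $mP$ whose $s$-jets are independent at a general point. Their Wronskian $w$, given locally by $\det(\partial^\beta f_i)_{|\beta|\le s}$, is a non-zero section of the determinant of the jet bundle. This determinant is $rmP+lK_W$ for some integer $l$.

We denote the strict transform of $G$ on $W$ also by $G$. Pushing the divisor of $w$ down to $X$, where the canonical class is trivial, gives
$$\operatorname{ord}_Gw\le rm\,T(D,G).$$

Let $x$ be a general point of $G$, so that $\operatorname{mult}_xw=\operatorname{ord}_Gw$. Since $G$ is $q$-exceptional and is not a component of $R$, Lemma 1.1 applies at $x$. Replace the $f_i$ by a basis of their span adapted to the order of vanishing at $x$, with orders $\mu_i$. For $k\le s$, the $k$-jets at $x$ of all the sections of $mP$ span a space of dimension at most $r_k-\sum_{1\le j\le k}e_j$. Hence
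$$\#\{i:\mu_i>k\}\ \ge\ r-r_k+\sum_{1\le j\le k}e_j,\qquad \#\{\beta:k<|\beta|\le s\}=r-r_k .$$
Expanding the determinant, and summing these relations over $0\le k\le s$, we obtain
$$\operatorname{mult}_xw\ \ge\ \sum_i\mu_i-\sum_{|\beta|\le s}|\beta|\ \ge\ \sum_{k=1}^s\sum_{j=1}^ke_j\ \ge\ \frac{s^{n+1}}{(n+1)^{n-1}(n+1)!}.$$
Now $r\sim s^n/n!$ and $s/m\to\epsilon(D)$, so the result follows on letting $m\to\infty$. ∎

We shall use two facts about volumes. The function $\operatorname{vol}$ is $C^1$ on the big cone, and its derivative in the direction of a prime divisor $G\not\subset\mathbf B_+(D)$ is $n\operatorname{vol}_{X|G}(D)$, where $\operatorname{vol}_{X|G}$ is the restricted volume [BFJ 09]. Also, $\operatorname{vol}_{X|G}^{1/(n-1)}$ is positive and concave on the open convex cone of classes with $G\not\subset\mathbf B_+$ [ELMNP 09].

**Corollary 1.3.** *Put $T=T(D,G)$ and $\theta=(n+1)^{-n}\epsilon(D)$. If $T<\theta$, then $G\not\subset\mathbf B_+(D)$ and*
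$$T\operatorname{vol}_{X|G}(D)\ \ge\ \frac1n\Big(1-\frac T\theta\Big)^{n-1}\operatorname{vol}(D).$$

*Proof.* For rational $t$ with $0\le t<\theta-T$, we have
$$T(D+tG,G)=T+t<\theta\le(n+1)^{-n}\epsilon(D+tG).$$
So $G\not\subset\mathbf B_+(D+tG)$, by Theorem 1.2.

For rational $T'<T$, write $D-T'G$ as an ample plus an effective $\mathbf Q$-divisor, and remove $G$ from the latter. This shows that $G\not\subset\mathbf B_+(D-T''G)$ for some $T''\ge T'$. By convexity, $G\not\subset\mathbf B_+(D+tG)$ for all $t\in(-T,\theta-T)$.

On this interval, $\phi(t)=\operatorname{vol}_{X|G}(D+tG)^{1/(n-1)}$ is positive and concave. For $-T<t<0$ we therefore have $\phi(0)\ge(1-T/\theta)\phi(t)$. The claim now follows from
$$\operatorname{vol}(D)=n\int_{-T}^0\phi(t)^{n-1}\,dt.\qquad∎$$

## 2. SOME COMBINATORICS OF THE EFFECTIVE CONE.

To apply Corollary 1.3, we need a big class containing $n+1$ prime divisors $G$ with coefficients close to the thresholds $T(D,G)$. We find one near a suitable flag of faces.

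**Lemma 2.1.** *Suppose that $\mathrm{Eff}(X)$ is finitely generated and $\rho(X)>n$. Then there exist prime divisors $G_0,\dots,G_n$, an effective divisor $M$ (possibly zero), and linear forms $\gamma_0,\dots,\gamma_n$ which are non-negative on $\mathrm{Eff}(X)$, such that $M+\sum G_i$ is big and*
$$\gamma_i(M)=0,\qquad\gamma_i(G_j)=0\ \ (j<i),\qquad\gamma_i(G_i)=1,\qquad\gamma_i(G_j)\le1\ \ (j>i).$$

*Proof.* Let $\mathcal G_{-1}$ be a finite set of prime divisors generating $\mathrm{Eff}(X)$. Choose a face of codimension $n+1$, and let $M$ be the sum of the generators lying on it. Let $\mathcal C_0$ be the image of $\mathrm{Eff}(X)$ modulo the span of this face. It is a pointed polyhedral cone of dimension $n+1$.

Suppose that we have a pointed polyhedral quotient cone $\mathcal C_i$ of dimension $n+1-i$, generated by the images of $\mathcal G_{i-1}$. Let $\mathcal G_i\subset\mathcal G_{i-1}$ consist of those divisors whose images span extremal rays of $\mathcal C_i$. These still generate $\mathcal C_i$. Take a linear form $\gamma_i$ which is positive on $\mathcal C_i\setminus\{0\}$, let $G_i$ maximize it on $\mathcal G_i$, and scale so that $\gamma_i(G_i)=1$. Define $\mathcal C_{i+1}$ to be the image of $\mathcal C_i$ modulo $G_i$. It is again pointed, because the ray of $G_i$ is extremal.

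We regard the $\gamma_i$ as forms on $N^1(X)_{\mathbf R}$. The displayed relations hold, since $G_j\in\mathcal G_i$ for $j\ge i$. Finally, the components of $M+\sum G_i$ span $N^1(X)_{\mathbf R}$. So this divisor lies on no supporting hyperplane of $\mathrm{Eff}(X)$, and is big. ∎

**Theorem 2.2.** *Let $X$ be a smooth projective $n$-fold with $K_X\sim0$. If $\mathrm{Eff}(X)$ is finitely generated and $\rho(X)>n$, then $X$ carries a big integral divisor $L$ with*
$$\epsilon(L)\le(2n+2)^{2n+2}.$$

*Proof.* With the notation of Lemma 2.1, set $\tau=1/(2n+2)$ and
$$L=M+\sum_{i=0}^nG_i,\qquad D=M+\sum_{i=0}^n\tau^iG_i .$$
Suppose that $\epsilon(L)>\tau^{-2n-2}$. Since $D-\tau^nL$ is effective, $D$ is big and
$$\theta=(n+1)^{-n}\epsilon(D)>\tau^{-2}.$$

Applying $\gamma_i$ to $D-tG_i$ gives
$$T_i:=T(D,G_i)\ \le\ \gamma_i(D)\ \le\ \frac{\tau^i}{1-\tau}\ \le\ 2 .$$
In particular $(1-T_i/\theta)^{n-1}\ge1-2(n-1)\tau^2\ge1-\tau$. Corollary 1.3 then yields
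$$\tau^i\operatorname{vol}_{X|G_i}(D)\ \ge\ \frac{(1-\tau)^2}{n}\operatorname{vol}(D)\qquad(0\le i\le n).$$

The volume is homogeneous of degree $n$, and its derivative in the direction of $M$ is non-negative. Euler's identity therefore gives
$$\operatorname{vol}(D)\ \ge\ \sum_{i=0}^n\tau^i\operatorname{vol}_{X|G_i}(D)\ \ge\ \frac{n+1}{n}(1-\tau)^2\operatorname{vol}(D).$$
This is absurd, since $(1-\tau)^2>1-2\tau=n/(n+1)$. ∎

**Remark 2.3.** Only the quotient cone $\mathcal C_0$ needs to be finitely generated. Thus the theorem also holds if $X$ has a birational contraction onto a $\mathbf Q$-factorial projective variety with finitely generated effective cone and Picard number greater than $n$. One applies the proof of Lemma 2.1 to that cone, takes strict transforms, and adds the contracted divisors to $M$.

## 3. FIBRATIONS WITH BOUNDED FIBRES.

In this section we make no assumption on the effective cone. That gaps in the growth of base loci produce fibrations is an idea from [EKL 95, Hwang & Keum 03, Nakamaye 05, Ambro & Ito 20]. We need to show in addition that the fibres are bounded and have trivial canonical class on a suitable model.

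**Theorem 3.1.** *Given $n$ and $c>0$, there is a number $v$ with the following property. Let $X$ be a smooth projective $n$-fold with $K_X\sim0$, carrying a big integral divisor $L$ with $\epsilon(L)\le c$. Then $X$ is isomorphic in codimension one to a projective $\mathbf Q$-factorial terminal variety $X'$ which has a contraction $f:X'\to B'$, with $0\le\dim B'<n$, and a Weil divisor $H'$ satisfying*
$$0<\operatorname{vol}(H'|_F)\le v$$
*on the general fibre $F$.*

*Proof.* We use the notation $Y,A,W,P,R$ of Section 1, with $D=L$. Now $A$ is an ample integral divisor. By [Birkar 23, Theorem 1.1], there is an $m_0$ depending only on $n$ such that $|m_0A|$ defines a birational map. We may assume that its moving part $|H|$ is free on $W$. Note that $m_0P-H$ is $\mathbf Q$-linearly equivalent to an effective divisor.

*Step 1: a gap.* Fix a countable algebraically closed field $k$ of definition for these data. Call a point of $W$ very general if it lies on no proper $k$-subvariety. Any two such points are conjugate over $k$.

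For $x$ very general and $t>0$, let $S_t(x)$ be the intersection of the supports of all effective $\mathbf Q$-divisors $\Gamma\sim_{\mathbf Q}P$ with $\operatorname{mult}_x\Gamma>t$. If there are none, $S_t(x)=W$. Let $d(t)$ be the dimension of $S_t(x)$ at $x$. It is independent of $x$ and non-decreasing in $t$. If $d(t)=0$, then $P\cdot C\ge t\operatorname{mult}_xC$ for every curve $C$ through $x$. Hence $d(t)\ge1$ for $t>c$.

The differentiation lemma ([EKL 95, Proposition 2.3], in the form of [Ambro & Ito 20, Lemma 2.18]) states that, for any irreducible component $Z\ni x$ of $S_t(x)$ and any effective $\Gamma\sim_{\mathbf Q}P$,
$$\operatorname{mult}_Z\Gamma\ \ge\ \operatorname{mult}_x\Gamma-t. \tag{1}$$

In Step 5 we shall define a positive integer $a(t)$ depending only on $n$ and $t$. Put $t_0=\lfloor c\rfloor+1$ and $t_{j+1}=2t_j+na(t_j)$. The numbers $d(t_0)\le\dots\le d(t_n)$ lie between $1$ and $n$, so two consecutive ones agree. We thus obtain an integer $t$, bounded in terms of $n$ and $c$, with
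$$d(t)=d(t')=d,\qquad t'=2t+na(t).$$

If $d=n$, then no $\Gamma$ has multiplicity greater than $t$ at $x$, and so $\operatorname{vol}(L)=P^n\le t^n$. We then take $X'=X$, $H'=L$ and $B'$ a point.

Assume from now on that $d<n$, and let $Z\ni x$ be a $d$-dimensional component of $S_t(x)$. It is a component of $S_u(x)$ for all $u\in[t,t']$.

*Step 2: the varieties $Z$ form a fibration.* Let $y\in Z$ be a very general point of $W$ lying on no other component of $S_{t'}(x)$. By (1), any $\Gamma$ with multiplicity greater than $t'$ at $x$ has multiplicity greater than $t'-t\ge t$ at $y$. Hence $S_t(y)\subset S_{t'}(x)$. Since $S_t(y)$ has dimension $d$ at $y$, its only component through $y$ is $Z$.

By conjugacy, $S_t(x)$ has a unique component $Z_x$ through $x$ for every very general $x$, and this component is defined over $k(x)$. So $x\mapsto Z_x$ defines a rational map to a Chow variety. As $Z_y=Z_x$ for $y$ as above, the closures of its very general fibres are the $Z_x$. After blowing up $W$, we have a morphism $g:W\to B$ onto a smooth projective variety, and $Z$ is a smooth very general fibre.

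For $u\in[t,t']$ and $m$ sufficiently divisible, consider the sections of $mP$ with multiplicity greater than $mu$ at $x$. Their base ideal $\mathfrak b_u$ has zero set $S_u(x)$. So at the generic point of $Z$ it is primary to the maximal ideal, and by (1) it has order at least $m(u-t)$ there.

*Step 3: the degree of $Z$.* On a resolution of $\mathfrak b_{2t}$, write $mP=Q+\Phi$ with $Q$ free and $\Phi$ the fixed part. Since $P$ and $Q$ are nef and $\Phi$ is effective, we have $Q^n\le(mP)^dQ^{n-d}$, and
$$(mP)^n-(mP)^dQ^{n-d}\ \ge\ (mP)^dQ^{n-d-1}\Phi\ \ge\ (mt)^{n-d}\,(mP)^d\cdot Z .$$
For the last inequality, the components of $\Phi$ dominating $Z$ contribute $(mP)^d\cdot Z$ times the Samuel multiplicity of $\mathfrak b_{2t}$ along $Z$. This multiplicity is at least $(mt)^{n-d}$.

On the other hand, counting the conditions imposed at $x$ and applying Fujita approximation on the blow-up of $x$ ([Lazarsfeld 04], §11.4) gives
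$$\limsup Q^n/m^n\ge P^n-(2t)^n.$$
Comparing the two estimates, we obtain $t^{n-d}P^d\cdot Z\le(2t)^n$. In particular,
$$P^d\cdot Z\ \le\ v_0:=(2t)^n. \tag{2}$$

*Step 4: the canonical class of $Z$.* The log canonical threshold of $\mathfrak b_{t'}$ at the generic point of $Z$ is at most $n/(m(t'-t))$. Take the average of many general members of the corresponding linear system, and multiply it by this threshold. We obtain an effective $\Gamma\sim_{\mathbf Q}\eta P$, with
$$\eta\le n/(t'-t)\le1/a(t),$$
for which $Z$ is a log canonical centre.

The map $q$ is an isomorphism at the generic point of $Z$, so $q(Z)$ is a log canonical centre of $(Y,q_*\Gamma)$. Let $Z^\nu$ be its normalization. By subadjunction [Kawamata 98, Fujino & Hashizume 23], $(K_Y+q_*\Gamma)|_{Z^\nu}-K_{Z^\nu}$ is the sum of an effective divisor and the pushforward of a nef divisor from a birational model. Intersecting with $A^{d-1}$ and using (2), we get
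$$K_Z\cdot P^{d-1}\ \le\ \eta\,P^d\cdot Z\ \le\ v_0/a(t). \tag{3}$$

*Step 5: $Z$ has numerical Kodaira dimension zero.* For integers $a\ge1$ and $b\ge0$, set
$$h_Z(a,b)=h^0(Z,aK_Z+bH|_Z).$$
The system $|H|$ maps $Z$ birationally onto a variety of degree at most $m_0^nv_0$. By Noetherian induction, such varieties have resolutions lying in finitely many smooth projective families over connected bases, each carrying the pullback of the hyperplane class.

The numbers $h_Z(a,b)$ can be computed on any resolution of the image. They are constant in each of these families, by the invariance of plurigenera twisted by a semipositive line bundle [Păun 07]. Hence $h_Z$ belongs to a finite list of functions, depending only on $n$ and $t$.

Let $z$ be a general point of $Z$, let $\Sigma\in|aK_Z+bH|_Z|$, and let $\Sigma'$ be the part of $\Sigma$ passing through $z$. No component of $\Sigma'$ lies in the effective divisor representing $m_0P-H$. Therefore
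$$\operatorname{mult}_z\Sigma\ \le\ \Sigma'\cdot H^{d-1}\ \le\ m_0^{d-1}\,\Sigma\cdot P^{d-1}.$$
If $a\le a(t)$, then (2) and (3) bound the right-hand side by $e=m_0^n(1+b)v_0$. Thus
$$h_Z(a,b)\ \le\ \beta(b):=\binom{e+n}{n}\qquad\text{for }a\le a(t). \tag{4}$$

We can now define $a(t)$. For each function $h$ on the finite list which is unbounded in $a$ for some $b$, choose one pair $(a,b)$ with $h(a,b)>\beta(b)$. Let $a(t)$ be the largest of the chosen $a$, or $1$ if there are none. Neither the list nor $\beta$ depends on $t'$, so this definition is not circular.

By (4), $h_Z(a,b)$ is then bounded in $a$ for each $b$. Since $H|_Z$ is big and $K_Z\sim R|_Z$ is effective, this says that $K_Z$ has numerical dimension zero.

*Step 6: the model $X'$.* Let $M$ be the pushforward to $X$ of the pullback by $g$ of a general very ample divisor on $B$. It is movable. Every $p$-exceptional divisor occurs in $R$, so $p^*M|_Z\le lR|_Z$ for some $l$. Hence $p^*M|_Z$ has numerical dimension zero, and $g$ is the Iitaka fibration of $M$.

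A klt pair has a good minimal model when its log canonical divisor has numerical dimension zero on the very general fibre of its Iitaka fibration ([Gongyo & Lehmann 13, Theorem 4.3]; see also [Lai 11]). Apply this to $(X,\delta M)$ with $\delta$ small. Since $M$ is movable, the model $X'$ is isomorphic to $X$ in codimension one. The contraction $f:X'\to B'$ defined by $M$ is birationally equivalent to $g$.

Let $H'$ be the transform on $X'$ of a general member of $|H|$. It is big and movable, so after flops over $B'$ we may suppose it relatively nef. Its volume is then the same on all general fibres.

We may also assume that $W\to X'$ is a morphism. It induces a birational morphism from $Z$ to a very general fibre $F$ of $f$. This fibre is terminal with $K_F\sim0$, so $K_Z$ is an effective divisor whose components are precisely the exceptional divisors over $F$. Consequently
$$h^0(F,bH'|_F)=\max_a h_Z(a,b).$$
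The positive number $\operatorname{vol}(H'|_F)$ is therefore determined by $h_Z$, and takes only finitely many values. ∎

**Example 3.2.** The condition $\rho>n$ in Theorem 2.2 is sharp in every dimension. Let $E_1,\dots,E_n$ be pairwise non-isogenous elliptic curves, with points $e_i\in E_i$ of prime order $\ell$, and let
$$X=(E_1\times\dots\times E_n)/\langle(e_1,\dots,e_n)\rangle .$$
Then $\rho(X)=n$, and $\mathrm{Eff}(X)$ is generated by the fibres of the maps to the curves $E_i/\langle e_i\rangle$.

The pullback of any divisor on $X$ has degree divisible by $\ell$ on each $E_i$. The fibres of contractions of $X$ are translates of images of subproducts. So every positive volume on such a fibre is at least $\ell$. By Theorem 3.1, the infimum of $\epsilon(L)$ over big integral divisors $L$ tends to infinity with $\ell$.

## 4. FINITENESS OF FAMILIES.

We use the following result [JJZ 26, Corollary 1.9], which extends [Jiao 25]. Fix $n$ and $v$, and consider projective $n$-folds with canonical singularities and trivial canonical class. Those which have a contraction to a rationally connected variety, and a $\mathbf Q$-Cartier Weil divisor whose volume on the general fibre lies in $(0,v]$, are bounded in codimension one. When the base is a point, this comes down to [Birkar 23, Corollary 1.6].

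**Theorem 4.1.** *Fix $n\ge2$ and $c>0$. The irreducible $n$-folds carrying a big integral divisor $L$ with $\epsilon(L)\le c$ are bounded in codimension one. In particular, so are the irreducible $n$-folds with $\rho>n$ and finitely generated effective cone.*

*Proof.* Take $f:X'\to B'$ and $H'$ as in Theorem 3.1. The base $B'$ is rationally connected, by [Kollár & Larsen 09]. Indeed, otherwise its maximal rationally connected quotient would have positive dimension and pseudo-effective canonical class. The $1$-forms on this quotient would generate a proper subsheaf of $\Omega_X$ of non-negative degree. But $\Omega_X$ is stable, as the holonomy is irreducible.

The first claim now follows from the result just quoted, and the second from Theorem 2.2. ∎

It remains to pass from birational classes to deformation classes. We follow the method of [de Fernex & Hacon 11, FHS 25] for deforming flops.

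**Lemma 4.2.** *A birationally bounded set of Calabi–Yau $n$-folds, all of which are Mori dream spaces, meets only finitely many deformation classes.*

*Proof.* The members are birational to fibres of finitely many smooth projective families over smooth connected quasi-projective bases, and it suffices to treat one such family. Fix one member $X_0$ arising from it, and let $X$ be any other. Pulling back to a smooth connected curve $C$, we get a smooth family $\mathcal W\to C$ with fibres $\mathcal W_0$ and $\mathcal W_1$ birational to $X_0$ and $X$.

All the fibres have $h^2(\mathcal O)=0$, so the monodromy on $H^2(\mathbf Q)$ is finite by the Hodge index theorem. After a finite étale base change it is trivial. By the theorem of the fixed part, every divisor class on $\mathcal W_1$ is then the restriction of a $\mathbf Q$-divisor on $\mathcal W$.

Since $\mathcal W_1$ has a good minimal model, $\mathcal W$ has one over $C$ [HMX 18, Theorem 1.2]. We reach such a model $\mathcal X\to C$ by a minimal model program with scaling. It is $\mathbf Q$-factorial, and $K_{\mathcal X}\sim_{\mathbf Q}0$ over $C$.

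Discrepancies increase strictly over the loci modified by the program. By adjunction, each fibre $\mathcal X_s$ is therefore terminal, and $\mathcal X\dashrightarrow\mathcal W$ is an isomorphism at the generic point of each prime divisor on $\mathcal X_s$. Thus $\mathcal X_1$ is isomorphic to $X$ in codimension one. Moreover, there is a $\mathbf Q$-divisor $\mathcal A$ on $\mathcal X$ whose restriction to $\mathcal X_1$ corresponds to an ample divisor $A$ on $X$.

Let $\mathcal H$ be relatively ample on $\mathcal X$. For $\lambda\ge0$, let $A_\lambda$ be the class on $X$ corresponding to $\mathcal A+\lambda\mathcal H$. It is an ample class plus a movable one, so $\mathbf B_+(A_\lambda)$ contains no divisor.

Suppose that $\lambda$ is rational and $\mathcal A+\lambda\mathcal H$ is big over $C$. Run its minimal model program with scaling of $\mathcal H$ [BCHM 10]. The steps are crepant, so all the fibres remain normal with canonical singularities. Each step contracts only curves on which some relatively nef class $\mathcal A+\lambda'\mathcal H$, with $\lambda'\ge\lambda$, is trivial.

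Inductively, the fibre over $1$ remains isomorphic to $X$ in codimension one. No divisor on it is contracted, because $\mathbf B_+(A_{\lambda'})$ contains none. No divisor is extracted, because $X$ is terminal. At the end $\mathcal A+\lambda\mathcal H$ is relatively nef, so its volume on the generic fibre equals $\operatorname{vol}(A_\lambda)\ge A^n$.

By continuity of the volume, $\mathcal A$ is itself big over $C$, and we may take $\lambda=0$. We obtain a family $\mathcal X'\to C$ such that $A$ is nef on $\mathcal X'_1$. This gives a small morphism $\mathcal X'_1\to X$, which is an isomorphism since $X$ is smooth.

The fibre $\mathcal X'_0$ is canonical, has numerically trivial canonical class, and is birational to $X_0$. So $X_0\dashrightarrow\mathcal X'_0$ is a birational contraction. A Mori dream space has only finitely many of these [Hu & Keel 00]. Hence $\mathcal X'_0$ carries an ample line bundle of degree bounded in terms of $X_0$ alone.

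Since $H^2(\mathcal O_{\mathcal X'_0})=0$, this bundle extends to nearby fibres, where it is ample of the same degree. The family is smooth over a Zariski neighbourhood of $1\in C$, so the nearby fibres other than $\mathcal X'_0$ are smooth deformations of $X$. They lie in a bounded family depending only on $X_0$ [Birkar 23, Corollary 1.6], and hence in finitely many deformation classes. ∎

Theorem 4.1 and Lemma 4.2 together give the main result.

**Theorem 4.3.** *For each $n\ge3$, the Calabi–Yau $n$-folds which are Mori dream spaces and have Picard number greater than $n$ form finitely many deformation families.*

In particular, they have finitely many diffeomorphism types. For $n=3$, only finitely many cubic forms in four or more variables arise as cup forms of Calabi–Yau threefolds with finitely generated Cox ring.

## 5. CONCLUDING REMARKS.

For $n=2$, Theorem 4.1 recovers the boundedness in Nikulin's theorem, with its exact threshold $\rho\ge3$. The argument uses neither reflection groups nor hyperbolic geometry, and Theorem 4.1 applies equally to projective hyperkähler manifolds. By Remark 2.3, it also covers manifolds whose own effective cone is not polyhedral, provided that some birational contraction of Picard number greater than $n$ has finitely generated effective cone.

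We have not proved Yau's conjecture in general. What remains are the manifolds with $\rho\le n$, and those which are not Mori dream spaces. Theorem 4.1 reduces birational boundedness for these to a single local estimate: an upper bound for the Seshadri constant of one big line bundle. K3 surfaces and Example 3.2 show that such a bound cannot follow from $K_X\sim0$ alone. It would have to use a further condition such as $h^{2,0}=0$, which entered our argument only in Lemma 4.2.
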